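\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\spc}{\text{spin}^c}
\newcommand{\Uone}{\text{U}(1)}

\begin{document}

\title{Smooth monodromy and simultaneous resolution\\
of quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
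We prove that a smoothing of a quotient surface singularity, or of a rational
surface singularity with reduced fundamental cycle, has monodromy of finite
order in the smooth mapping class group if and only if it admits a
simultaneous resolution after base change. In particular, a Dehn twist along
a lens space can be an exotic diffeomorphism of infinite order.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In this paper we apply the extended monopole equations of Fr\o yshov
\cite{Fr06} to the monodromy of surface singularities. By Brieskorn
\cite{Br2}, every deformation of a rational double point admits a
simultaneous resolution after a finite base change. Hence the monodromy of
its Milnor fibration has finite order as a diffeomorphism up to isotopy.
Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz \cite{KLMM1} suggested that,
conversely, the absence of a simultaneous resolution might be explained by
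the monodromy having infinite order. They proved this for weighted homogeneous
hypersurfaces of geometric genus one, and then in \cite{KLMM2} for equivariant
smoothings of non-rational weighted homogeneous singularities. (For related
results on Dehn twists see \cite{KMT,KPT}, and for closed surfaces
\cite{YZ}.)

This leaves out the rational singularities. Here the answer must depend on the
smoothing, since by Artin \cite{Ar2} a simultaneous resolution exists over
exactly one component of the deformation space, the \emph{Artin component}.
The methods of \cite{KLMM1,KLMM2} do not apply, because the Milnor fibre has
$b_2^+=0$ and the link has no reduced Floer homology. To our knowledge the
question has been open even for cyclic quotient singularities. We answer it
for all quotient singularities and for all rational singularities with reduced
fundamental cycle. We do not settle it for the remaining rational
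singularities.

We first fix some terminology. Let $\cX\to\Delta$ be a deformation of a normal
surface singularity $(X,x)$ over a small closed disk. We always take $\cX$ to
be cut out by a closed Milnor ball, and we shrink $\Delta$ whenever
convenient. The boundaries of the fibres $X_t$ then form a trivial bundle over
all of $\Delta$. If $\cX$ is a smoothing with Milnor fibre $M$, the bundle
$\cX|_{\partial\Delta}$ therefore has a monodromy
\[\psi\in\pi_0\Diff(M,\partial M).\]
A \emph{base change} is a substitution $t\mapsto t^n$, and it replaces $\psi$
by $\psi^n$. A \emph{simultaneous resolution} is a proper morphism
$\cR\to\cX$ such that $\cR\to\Delta$ is a submersion and each $R_t\to X_t$ is
a resolution. Since $(-1)$--curves are stable under deformation and can be
blown down in families, we may always arrange that $R_0$ is the minimal
resolution. The nearby $R_t$ are then minimal too.

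\begin{thm}\label{thm:main}
Let $(X,x)$ be a quotient surface singularity, or a rational surface
singularity with reduced fundamental cycle. For any smoothing $\cX\to\Delta$
of $X$ the following are equivalent:
\begin{description}
\item[(i)] The monodromy has finite order in $\pi_0\Diff(M,\partial M)$.
\item[(ii)] $\cX$ has a simultaneous resolution after base change.
\end{description}
\end{thm}

The smoothing need not be equivariant, generic or $\Q$--Gorenstein.

When $M$ is simply-connected, no such result holds in the topological
category. Indeed, $H_2(M)$ is a definite lattice, so a power of $\psi$ acts
trivially on it. By Orson--Powell \cite[Corollary~C]{OP}, a homeomorphism of a
simply-connected $4$--manifold which fixes the boundary and acts trivially on
$H_2$ is topologically isotopic to the identity relative to the boundary,
provided the boundary is a rational homology sphere.

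The next corollary complements the main theorem of \cite{KLMM2}, which
concerns boundary Dehn twists on fillings with $b_2^+>0$.

\begin{cor}\label{cor:twist}
Let $M$ be the Milnor fibre of a smoothing component of a quotient singularity
$X=\C^2/\Gamma$. Let $\tau$ be the Dehn twist along
$\partial M=S^3/\Gamma$ defined by the scalar action of $\Uone$. Then $\tau$
has finite order in $\pi_0\Diff(M,\partial M)$ if and only if the component is
the Artin component.
\end{cor}

\begin{proof}
The space of first order deformations of $X$ embeds in
$H^1(\C^2\setminus0,\Theta)^\Gamma$, see \cite{Sch}, and the grading on this
space is negative. By \cite{Pin} the versal deformation is therefore
$\C^*$--equivariant, and every orbit in its base has the origin in its
closure. The orbit of a general point of the given component defines an
equivariant smoothing. By \cite[Proposition~2.14]{KLMM1} a non-zero power of
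its monodromy is equal to $\tau$. Now apply Theorem~\ref{thm:main}.
\end{proof}

By \cite{PPSU}, these Milnor fibres account for all minimal symplectic
fillings of the link, up to diffeomorphism. For a small example, let $X$ be
the cyclic quotient whose resolution consists of a $(-4)$--curve and a
$(-2)$--curve. It has a non-Artin component \cite{KSB} whose Milnor fibre $M$
is the rational blow-down of the resolution along the $(-4)$--curve. The
$(-2)$--curve kills the meridian of the $(-4)$--curve, so $M$ is
simply-connected, with $b_2=1$ and boundary $L(7,2)$. The twist along this
lens space is topologically isotopic to the identity, but no non-zero power of
it is smoothly so.

The proof of the theorem runs as follows. We attach curves to $X$ so that the
result blows down to a simpler singularity, an idea taken from de~Jong--van
Straten \cite{dJvS}. If $\psi$ is trivial, the enlarged family over
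$\partial\Delta$ can be filled in two ways, and we obtain a bundle of negative
definite $4$--manifolds over $S^2$. The reducible monopoles on this bundle are
in general not regular. Following \cite{Fr06} we make them regular by adding a
parameter $z\in\C^k$ to the Dirac equation, and we recover the original moduli
space as the zero set of $z$. This gives relations among the triple cup
products of the total space (Proposition~\ref{prop:vanish}). For closed fibres
these relations are due to Baraglia \cite{Bar}, who used Bauer--Furuta
invariants; see \cite{KT} for related constraints with boundary. The main
point of this paper is that they force a simultaneous resolution to exist.

\section{Preliminaries on quotient singularities}
\label{sec:prelim}

Let $V=\C^2/\Gamma$ be a quotient singularity with link $Y=S^3/\Gamma$, and
let $\pi:R\to V$ be its minimal resolution. We also write $R$ for the compact
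part bounded by $Y$. The exceptional curves are denoted $E_k$, and
$E_k^2=-b_k\le-2$. By \cite{Br1}, $V$ is determined by its weighted graph. The
graphs which occur are the chains, and the stars with three legs whose
determinants satisfy $\sum1/n_i>1$. This class of graphs is closed under
replacing a weight $b_k\ge3$ by $b_k-1$.

We regard $\Lambda=H_2(R;\Z)$ as a lattice in $H^2(R;\Q)$, and define $\om_k$
by $\om_k\cdot E_l=\delta_{kl}$. The canonical class is
$K=\sum(b_k-2)\om_k$. For $Z\in\Lambda$ set
\[\chi(Z)=-\tfrac12(Z^2+K\cdot Z).\]
Since $V$ is rational, $\chi(Z)\ge1$ for all $Z>0$, see \cite{Ar1}.

A characteristic class $c$ on a simply-connected $4$--manifold with boundary
$Y$ determines a $\spc$ structure. Let $\ind(c)$ be the complex index of its
Dirac operator after adding a tubular end, on which we use the round metric of
$Y$ and a connection with flat determinant. By the Atiyah--Patodi--Singer
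theorem, $\ind(c)-(c^2-\sigma)/8$ depends only on the induced $\spc$ structure
on $Y$. We call a characteristic class $c$ on $R$ \emph{short} if it has
maximal square in $c+2\Lambda$.

\begin{lemma}\label{lemma:index}
If $c$ is short then $\ind(c)=0$.
\end{lemma}

\begin{proof}
Write $c=2c_1(\cL)-K$ for an algebraic line bundle $\cL$ on $R$. Choose a
projective compactification $\bar V$ of $V$ with no further singular points,
and extend $\cL$ to its resolution $\bar R$. The reflexive hull $\cM$ of
$\pi_*\cL$ is an orbifold line bundle on $\bar V$. The Dirac indices on
$\bar R$ and $\bar V$ are the holomorphic Euler characteristics of $\cL$ and
$\cM$, see \cite{Kaw}. The orbifold $B^4/\Gamma$ with a tubular end has a
metric of positive scalar curvature, and the determinant line bundle is flat
there, so this piece has index zero. By excision and the Leray spectral
sequence,
\[\ind(c)=\chi(\bar R,\cL)-\chi(\bar V,\cM)
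=-\operatorname{length}(\cM/\pi_*\cL)-\operatorname{length}(R^1\pi_*\cL)\le0.\]
Both lengths vanish for the line bundle $\pi^*\cM/\text{torsion}$, see
\cite{Es}. This bundle agrees with $\cL$ away from the exceptional curves, so
the maximum of the index on $c+2\Lambda$ is zero. The maximum is attained
where the square is maximal.
\end{proof}

\begin{lemma}\label{lemma:cycle}
Suppose $b_k\ge3$ for some $k$. Then there is a cycle $A=\sum a_kE_k$, with
$a_k\ge1$ and $A\cdot E_k\le0$ for all $k$, such that
\begin{itemize}
\item $a_k=1$ whenever $b_k\ge3$, and
\item each connected component of the union of the $(-2)$--curves contains a
curve with $a_k=1$.
\end{itemize}
Moreover, if $a_m=1$ then $z_m\le\chi(Z)$ for every cycle
$Z=\sum z_kE_k\ge0$.
\end{lemma}

\begin{proof}
For a chain, or a star whose centre has weight at least $3$, take
$A=\sum E_k$. Otherwise the graph is a star with centre of weight $2$, and its
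first leg may be taken to be a single $(-2)$--curve. We read legs outwards
from the centre.

If a second leg has length one, give the coefficient $2$ to the centre and to
the initial string of $(-2)$--curves on the third leg, and give the
coefficient $1$ to all other curves. If not, then since some weight exceeds
$2$, the second leg is $(2,2)$ and the third is $(2,3)$ or $(3,2)$. The
coefficients on the centre and the three legs can then be taken to be
\[3;\ (2),\ (2,1),\ (2,1)\qquad\text{and}\qquad2;\ (1),\ (2,1),\ (1,1),\]
respectively. In each case the stated properties are immediate.

For the last assertion let $Z>0$, and set $A'=\min(A,Z)>0$ and $Z'=Z-A'$. If
$E_k$ occurs in $Z'$ then $A'$ and $A$ have the same coefficient at $E_k$, so
$A'\cdot E_k\le A\cdot E_k\le0$. Hence
\[\chi(Z)=\chi(A')+\chi(Z')-A'\cdot Z'\ge1+\chi(Z').\]
Since $z'_m\ge z_m-1$, the assertion follows by induction.
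\end{proof}

\begin{lemma}\label{lemma:span}
Suppose $b_l\ge3$ and set $\al=\om_l$. Let $\mathcal C$ be the set of
characteristic classes $c$ such that $c-2\al$, $c$ and $c+2\al$ are all short.
Then $\mathcal C$ spans $H^2(R;\Q)$.
\end{lemma}

\begin{proof}
A class $c$ is short precisely when $c\cdot Z+Z^2\le0$ for all $Z\in\Lambda$.
Any $Z$ can be written as $Z_1-Z_2$ with $Z_i\ge0$ having no common component,
and then $Z^2\le Z_1^2+Z_2^2$. It therefore suffices to test effective cycles
and their negatives. For $c=K-2D$ the condition becomes
\begin{equation}\label{eqn:short}
-\chi(Z)\le D\cdot Z\le\chi(Z)+K\cdot Z\qquad\text{for all $Z>0$}.
\end{equation}
Let $A$ be as in Lemma~\ref{lemma:cycle}, and let $m\ne l$ satisfy $a_m=1$.
For $Z>0$ we have $z_m\le\chi(Z)$, $z_l\le\chi(Z)$ and $z_l\le K\cdot Z$.
Hence \eqref{eqn:short} holds for $D=d\al$ and for $D=\om_m+d\al$ whenever
$d\in\{-1,0,1\}$. Thus $K$ and $K-2\om_m$ belong to $\mathcal C$.

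Let $H$ be the span of $\mathcal C$. We have shown that $H$ contains $\om_m$
for each $m\neq l$ with $a_m=1$. This includes all $m\ne l$ with $b_m\ge3$,
and since $K\in H$ it follows that $\om_l\in H$ as well.

The reflection in a $(-2)$--curve fixes $\al$ and preserves the set of short
classes, so it preserves $H$. If $b_m=2$ and $a_m=1$, the reflection in $E_m$
takes $\om_m$ to $\om_m+E_m$, whence $E_m\in H$. Further reflections show that
$H$ contains every curve in the component of $E_m$. By Lemma~\ref{lemma:cycle}
it therefore contains all $(-2)$--curves.

A class orthogonal to $H$ is now both a combination of $(-2)$--curves and
orthogonal to all of them. It vanishes because $\Lambda$ is definite.
\end{proof}

\section{The extended monopole equations over a sphere}
\label{sec:ext}

Let $U$ be a compact, simply-connected, oriented $4$--manifold with
$b_2^+(U)=0$ and boundary $Y=S^3/\Gamma$, where $\Gamma$ may be trivial. Let
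$N\to S^2$ be a smooth bundle with fibre $U$, together with a trivialization
$\partial N=Y\times S^2$. Since $H^j(U,Y;\Z)=0$ for $j\le1$, restriction to a
fibre is an isomorphism
\[H^2(N,\partial N;\Q)\to H^2(U,Y;\Q)=H^2(U;\Q).\]
We use it to regard classes on $U$ as classes on $N$. We write
$\al\beta\gamma$ and $p_1\al$ for the numbers obtained by evaluating these
products on the fundamental class of $N$. Here $p_1$ is the Pontryagin class
of the vertical tangent bundle.

\begin{prop}\label{prop:vanish}
If $c$ is a characteristic class on $U$ with $\ind(c)=0$, then $c^3=p_1c$.
\end{prop}

\begin{proof}
Because $H^1(U,Y;\Z)=0$, the $\spc$ structure on $U$ extends to a vertical
$\spc$ structure on $N$ which is pulled back from $Y$ over $\partial N$. Add a
tubular end to each fibre, and choose fibrewise metrics which are the fixed
product metric on the ends. We consider the monopole equations on the fibres,
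perturbed by a family of self-dual $2$--forms supported in $N$. The function
spaces are the weighted Sobolev spaces of \cite{Fr06,Fr08}.

On each fibre, $d^+$ maps the co-closed $1$--forms isomorphically onto the
self-dual $2$--forms, see \cite[Section~2]{Fr06}. Hence there is a smooth
family of reducible solutions $(A_b,0)$, $b\in S^2$. Let $D_b$ be the Dirac
operator of $A_b$. In the gauge $d^*a=0$ the equations for $(A_b+a,\Phi)$ read
\[d^+a=Q(\Phi),\qquad D_b\Phi+a\Phi=0,\]
where $Q$ is the usual quadratic map. The remaining gauge group is $\Uone$.
Let $\mathfrak M$ be the moduli space parametrized by $S^2$. Its reducible
part is a copy of $S^2$. Since $Y$ has positive scalar curvature, the
reducible is the only critical point over $Y$ and there are no non-constant
trajectories. Therefore $\mathfrak M$ is compact \cite{Fr08}. For a generic
perturbation its irreducible part $\mathfrak M^*$ is regular and oriented, of
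dimension
\[2\ind(c)-1+\dim S^2=1.\]

To describe the ends of $\mathfrak M^*$, choose $k\ge1$ and families of
negative spinors $\psi_1(b),\dots,\psi_k(b)$ which span the cokernel of $D_b$
for every $b$. The \emph{extended equations} for $(b,a,\Phi,z)$, where
$z\in\C^k$, are
\begin{equation}\label{eqn:ext}
d^+a=Q(\Phi),\qquad D_b\Phi+a\Phi+\sum_jz_j\psi_j(b)=0.
\end{equation}
They are equivariant if $\Uone$ acts on both $\Phi$ and $z$ with weight one.
(The holonomy term and the cut-off function of \cite[Section~3]{Fr06} are not
needed, since we have fixed the gauge and only use solutions close to the
reducibles.)

The linearization of \eqref{eqn:ext} at $(b,0,0,0)$ is surjective already for
fixed $b$. Its kernels form a complex vector bundle $\cK\to S^2$ of rank $k$,
and the index bundle of the family $D_b$ is $\cK-\C^k$. By the implicit
function theorem, the solutions of \eqref{eqn:ext} near the reducibles form a
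manifold which is equivariantly diffeomorphic to a neighbourhood of the zero
section in $\cK$. In this manifold the original solutions are the zeros of
$z$. Away from the zero section, regularity of $\mathfrak M^*$ means that $z$
vanishes transversely, and the two orientations of the zero set agree up to an
overall sign.

Choose a Hermitian metric on $\cK$ and a small regular value $r>0$ of the norm
function on $\mathfrak M^*$. The quotient by $\Uone$ of the sphere bundle of
radius $r$ is $\mathbb P(\cK)$, and $z$ defines a transverse section of
$\cO(1)^{\oplus k}$ over it. The zero set of this section is the boundary of
the compact oriented $1$--manifold obtained from $\mathfrak M$ by removing the
points of norm less than $r$. Hence
\[0=\langle c_1(\cO(1))^k,[\mathbb P(\cK)]\rangle
=-\langle c_1(\cK),[S^2]\rangle.\]

It remains to compute this number. Glue the product family $(-U)\times S^2$ to
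$N$ along a long neck. The Dirac operator on $Y$ is invertible, so the index
bundle of the resulting closed family differs from $\cK$ by a trivial bundle.
By the families index theorem its degree is the integral of
$(\hat c^3-p_1\hat c)/48$, where $\hat c$ is the first Chern class of the
$\spc$ structure. Rationally, $\hat c$ is the sum of $c$ and a class supported
in the product family. The latter is pulled back from $-U$ and contributes
nothing. Thus the degree is $(c^3-p_1c)/48$.
\end{proof}

\section{Two fillings of a family}
\label{sec:fill}

The induction in the next section produces deformations whose general fibre
may be singular, so we need a little more generality than in
Theorem~\ref{thm:main}. Let $\cX$ be any deformation of a rational singularity
$(X,x)$. By a \emph{generic resolution} of $\cX$ we mean a proper
bimeromorphic morphism $\cU\to\cX$ which is an isomorphism over a
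neighbourhood of $X\setminus\{x\}$, and such that $\cU\to\Delta$ is a
submersion over $\Delta^*=\Delta\setminus\{0\}$. We call $\cU$ \emph{fillable}
if its monodromy relative to the boundary has finite order. In that case,
after base change, $\cU|_{\partial\Delta}$ extends to a smooth bundle over
$\Delta$, compatibly with the trivialization of the boundary.

Fix a fillable generic resolution $\cU$. Suppose we are also given
\begin{itemize}
\item a normal surface $W$ whose only singularity is $(X,x)$;
\item a proper bimeromorphic morphism $W\to V$, where $V$ is a smooth germ or
a quotient singularity, whose exceptional curves $F_1,\dots,F_r$ all pass
through $x$;
\item disjoint smooth holomorphic disks $\tilde C_i\subset W\setminus\{x\}$,
where $\tilde C_i$ meets $F_i$ transversely in one point and misses the other
$F_j$.
\end{itemize}
Since the fibres of $W\to V$ have dimension at most one, $\cX$ extends to a
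deformation $\cW$ of $W$. Since the first direct image of $\cO_W$ vanishes,
$\cW$ blows down to a deformation $\cV$ of $V$. For both facts see
\cite[11.4]{KoM1}. Using a product chart around $\tilde C_i\cap F_i$, extend
$\tilde C_i$ to a family of disks $S_i\cong D^2\times\Delta$. For a small
enough representative of $\cV$ these are properly embedded in $\cW$. The
divisor $S=\sum S_i$ has positive degree on each $F_i$, so it is ample over
$\cV$.

We take the Milnor ball $\cX\subset\cW$ to be disjoint from $S$. Outside its
interior, $\cW$ is a smooth bundle over $\Delta$. Replacing $\cX$ by $\cU$ we
obtain a generic resolution $\cU_W$ of $\cV$, whose fibre over
$t\in\partial\Delta$ we call $U$. It is fillable: replacing $\cX$ by the
filling of $\cU$ gives a smooth bundle $N_+\to\Delta$ which extends
$\cU_W|_{\partial\Delta}$. Note that $N_+$ agrees with $\cW$ outside $\cX$,
and in particular near $S$.

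Now suppose that $\cV$ has a simultaneous resolution $\cR$, with minimal
fibres. For $t\ne0$ the fibre of $\cU_W$ is obtained from $R_t$ by a sequence
of blow-ups. After base change the centres form sections over $\Delta^*$, and
these extend over $0$ because the map $\cU_W\dashrightarrow\cR$ is
bimeromorphic. Blowing up the sections one after another, we obtain a
submersion $\cR'\to\Delta$ which agrees with $\cU_W$ over $\Delta^*$. Any
order may be used in which infinitely near points come after the points they
lie over. Set
\[N=N_+\cup(-\cR'),\]
where the two halves are glued over $\partial\Delta$. This is a bundle over
$S^2$ as in Section~\ref{sec:ext}, with fibre $U$. We write
$e_1,\dots,e_n\in H^2(U;\Q)$ for the classes of the total transforms of the
centres, so that $e_a\cdot e_b=-\delta_{ab}$.

Let $S'_i$ be the strict transform of $S_i$ in $\cR'$. After blowing up
finitely many points of $S_i$ over $t=0$, the map $S_i\dashrightarrow S_i'$
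becomes a morphism $\tilde S_i\to S_i'$. Gluing over $\partial\Delta$ gives a
$4$--manifold
\[\Sigma_i=S_i\cup(-\tilde S_i)\]
with a map $(\Sigma_i,\partial\Sigma_i)\to(N,\partial N)$. Let
$L_i\in H^2(U;\Q)$ be dual to the disk $S_i\cap U$.

\begin{lemma}\label{lemma:positive}
For all $\al,\beta\in H^2(U;\Q)$ one has
$\al\beta L_i=\langle\al\beta,[\Sigma_i]\rangle$. If $\al$ has non-zero degree
on some compact curve in $S_i'$, then $\al^2L_i\ne0$.
\end{lemma}

\begin{proof}
The class in $H^2(N;\Q)$ dual to $\Sigma_i$ restricts to $L_i$ on a fibre. It
restricts to zero on $\partial N$, because $\partial\Sigma_i$ is homologous to
the product of $S^2$ with a knot in a rational homology sphere. It is
therefore the extension of $L_i$ used in Section~\ref{sec:ext}. This proves
the first assertion.

The manifold $\Sigma_i$ is the connected sum of $D^2\times S^2$ with copies of
$\C\mathbb P^2$, all with the same orientation. Its intersection form is
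semi-definite, so a class in $H^2(\Sigma_i,\partial\Sigma_i;\Q)$ of square zero
vanishes on all the exceptional curves of $\tilde S_i$. Every compact curve in
$S_i'$ is the image of one of these curves, and the second assertion follows.
\end{proof}

\begin{lemma}\label{lemma:morphism}
Let $\cR''$ be obtained from $\cR$ by performing the first few (possibly all)
of the blow-ups above, and let $S''\subset\cR''$ be the strict transform of
$S$. Suppose that $S''$ contains no compact curve, and that over $\Delta^*$
its pull-back to $\cU_W$ equals $S$. Then $\cX$ has a simultaneous resolution.
\end{lemma}

\begin{proof}
Choose a manifold $\mathcal T$ which dominates $\cU_W$ and has projective
bimeromorphic morphisms $f:\mathcal T\to\cW$ and $g:\mathcal T\to\cR''$. By
hypothesis the divisor
\[G=f^*S-g^*S''\]
is supported over $t=0$. It does not contain the strict transform of $V$. The
central fibres of $\cW$ and $\cR''$ are irreducible, so $G$ is exceptional for
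both $f$ and $g$.

Both $S$ and $S''$ are nef over $\cV$. Hence $G$ is $g$--nef and $-G$ is
$f$--nef. By the negativity lemma \cite[Lemma~3.39]{KoM2}, an exceptional
divisor which is relatively nef is $\le0$. Therefore $G=0$. A curve contracted
by $g$ thus has degree zero on $f^*S$, and since $S$ is ample over $\cV$ it is
contracted by $f$. It follows that $\cR''\dashrightarrow\cW$ is a morphism.
Its restriction over $\cX$ is a simultaneous resolution.
\end{proof}

\section{Applying the cubic relations}
\label{sec:apply}

\begin{prop}\label{prop:quotient}
If a deformation $\cX$ of a quotient singularity $X$ has a fillable generic
resolution, then it has a simultaneous resolution after base change.
\end{prop}

\begin{proof}
We use induction on the sum of the numbers $b_k-2$ for $X$. If the sum is
zero, $X$ is a rational double point and Brieskorn's theorem applies.

Otherwise, lower one weight $b_j\ge3$ of $X$ by one, and let $V$ be the
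quotient singularity with the resulting graph. From now on the notation of
Section~\ref{sec:prelim} refers to $V$. Choose a point $q\in E_j$ lying on no
other $E_k$, and a disk $C\subset R$ which meets the exceptional set only at
$q$, transversely. Let $R_q$ be the blow-up of $R$ at $q$. Contracting the
strict transforms of all the $E_k$ gives a surface $W$. Its singular point has
the same graph as $X$ and is therefore isomorphic to $X$. The morphism
$W\to V$ has a single exceptional curve, and the strict transform $\tilde C$
of $C$ is a disk as required in Section~\ref{sec:fill}. We drop the index $i$.

Since $\cU_W$ is a fillable generic resolution of $\cV$, the induction
hypothesis provides a simultaneous resolution $\cR$ of $\cV$ after base
change. The strict transform $S_\cR$ of $S$ in $\cR$ cuts out a divisor $C+Z$
on the central fibre $R$, where $Z\ge0$ is exceptional. We choose $\cR$ so that
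the sum of the coefficients of $Z$ is minimal. In $H^2(U;\Q)$ we have
\[L=C+Z-\sum_am_ae_a,\]
where $m_a\ge0$ is the multiplicity of the strict transform of the disk at the
$a$th centre.

The rational intersection numbers of $L$ with itself and with the canonical
class can be computed in the complement of the Milnor ball $\cX$, which is a
smooth family over $\Delta$ bounded by rational homology spheres. They
therefore agree with the corresponding numbers for $\tilde C\subset R_q$,
namely $C^2-1$ and $K\cdot C+1$. This gives
\begin{equation}\label{eqn:numbers}
2\,C\cdot Z+Z^2=\sum_am_a^2-1,\qquad K\cdot Z+\sum_am_a=1.
\end{equation}
Since $K\cdot Z\ge0$ there are two cases.

{\bf Case 1:} $K\cdot Z=1$. We show that this cannot occur. All $m_a$ vanish,
so $L\in H^2(R;\Q)$, and $Z$ contains a curve $E_l$ with $b_l=3$. Set
$\al=\om_l$. Some compact curve in $S'$ maps onto $E_l$, so
Lemma~\ref{lemma:positive} gives
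\begin{equation}\label{eqn:nonzero}
\al^2L\ne0.
\end{equation}

On the other hand, let $\mathcal C$ be the set in Lemma~\ref{lemma:span}. Let
$c\in\mathcal C$ and $c'=c\pm\sum e_a$. By Lemma~\ref{lemma:index} the three
classes $c'$ and $c'\pm2\al$ have index zero, since adding $\pm\sum e_a$ does
not change the square minus the signature. By Proposition~\ref{prop:vanish}
the polynomial $P(y)=y^3-p_1y$ vanishes on all three. Hence
\[0=P(c'+2\al)-2P(c')+P(c'-2\al)=24\,\al^2c'.\]
Adding the equations for the two choices of $c'$ gives $\al^2c=0$. Since
$\mathcal C$ spans $H^2(R;\Q)$, this contradicts \eqref{eqn:nonzero}.

{\bf Case 2:} $K\cdot Z=0$. Now $Z$ consists of $(-2)$--curves, one of the
$m_a$ equals $1$, and the others vanish. We claim that $Z=0$. If not, then
\eqref{eqn:numbers} gives
\[(C+Z)\cdot Z=\tfrac12Z^2<0,\]
so $d=(C+Z)\cdot E_k<0$ for some component $E_k$ of $Z$. This curve does not
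deform to the nearby fibres of $\cR$, because there $S_\cR$ cuts out an
irreducible non-compact curve. It can therefore be flopped \cite{BR,Reid}. The
flop is another simultaneous resolution of $\cV$, and it acts on $H^2(R;\Q)$
by the reflection in $E_k$. Thus it replaces $Z$ by $Z+dE_k$, contradicting
minimality.

Since $Z=0$, the surface $S_\cR$ is smooth over $\Delta$ with central fibre
$C$. A centre of positive multiplicity can only lie over centres of positive
multiplicity. Hence the centre with $m_a=1$ is a section of $\cR$ itself, and
we may take it to be the first one. It is contained in $S_\cR$. Let $\cR''$ be
the blow-up of $\cR$ along this section. The strict transform $S''$ is again a
family of disks, and the later centres have multiplicity zero.
Lemma~\ref{lemma:morphism} now completes the induction.
\end{proof}

\begin{prop}\label{prop:reduced}
Let $\cX$ be a smoothing of a rational singularity $X$ with reduced
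fundamental cycle. If its monodromy has finite order, then $\cX$ has a
simultaneous resolution after base change.
\end{prop}

\begin{proof}
By \cite{dJvS}, the data of Section~\ref{sec:fill} exist with $V$ smooth and
such that each disk $\tilde C_i$ embeds in $V$. We take $\cU=\cX$ and
$\cR=\cV\cong V\times\Delta$. Each $S_i$ then embeds in $\cV$, so its
multiplicities $m_{ia}$ at the centres are $0$ or $1$, and
\[L_i=-\sum_am_{ia}e_a.\]
Set $I_a=\{i:m_{ia}=1\}$. This set is non-empty because $S$ is ample over
$\cV$. If the centre $b$ lies over the centre $a$ then $I_b\subset I_a$.

\emph{We claim that any two of the sets $I_a$ are nested or disjoint.} All the
classes $\sum\epsilon_ae_a$ with $\epsilon_a=\pm1$ have index zero, so the
polynomial $y^3-p_1y$ vanishes on them by Proposition~\ref{prop:vanish}.
Taking the coefficient of $\epsilon_a\epsilon_b\epsilon_c$ shows that
$e_ae_be_c=0$ for distinct $a,b,c$. Hence for $a\neq b$,
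\begin{equation}\label{eqn:linear}
e_ae_bL_i=-(e_a^2e_b)\,m_{ia}-(e_ae_b^2)\,m_{ib}.
\end{equation}

Suppose that $I_a$ and $I_b$ are neither nested nor disjoint, and that $a$ is
blown up before $b$. Neither centre lies over the other, so their total
transforms are disjoint over $\Delta^*$. Let $D_a,D_b\subset\cW$ and
$D_a',D_b'\subset\cR'$ be the closure in $\cW$ and the total transform in
$\cR'$ of these two divisors.

The Milnor fibre is Stein and so has $H_3=0$. Hence the part of $D_a$ inside
$\cX$ can be replaced by a chain in the filling of $\cX$ with the same
boundary. Together with $D'_a$ and the rest of $D_a$, this forms a cycle in
$N$ dual to $e_a$. The same applies to $b$. By Lemma~\ref{lemma:positive},
\[e_ae_bL_i=(D_a\cdot D_b\cdot S_i)_{\cW}-(D_a'\cdot D_b'\cdot S_i')_{\cR'}.\]
We evaluate the two terms.

The central fibre of $D_a$ is supported in $\bigcup F_j$. Therefore $D_a$
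misses $S_i$ if $i\notin I_a$, and otherwise it cuts out a section of $S_i$
through the point $\tilde C_i\cap F_i$. The same holds for $D_b$. So the first
term, which we call $k_i$, is positive for $i\in I_a\cap I_b$ and zero
otherwise.

Let $\nu$ be the intersection number of the $b$th centre with the total
transform of the $a$th. Then $D_a'\cdot D_b'$ is $\nu$ times the class of a
fibre of the $b$th exceptional divisor, so the second term is $\nu m_{ib}$.

Comparing with \eqref{eqn:linear} we find constants $u,v$ such that
\[k_i=u\,m_{ia}+v\,m_{ib}\qquad\text{for all $i$}.\]
Taking $i\in I_a\setminus I_b$ gives $u=0$, and taking
$i\in I_b\setminus I_a$ gives $v=0$. This is impossible, since $k_i>0$ for
$i\in I_a\cap I_b$. The claim is proved.

Now perform the blow-ups in an admissible order in which $|I_a|$ is
non-increasing. We show by induction that the strict transforms of the $S_i$
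remain families of disks. Suppose this holds just before the $b$th blow-up.
The $b$th centre is contained in $S_j$ for $j\in I_b$, so it suffices to show
that it is disjoint from $S_j$ for $j\notin I_b$.

If it is not, choose $i\in I_b$. The strict transforms of $S_i$ and $S_j$ then
meet over $t=0$. The intersection number of their fibres is independent of
$t$, so they also meet over $t\ne0$. As they are disjoint in $\cW$, some later
centre $c$ satisfies $i,j\in I_c$. By the claim, $I_c$ strictly contains
$I_b$, which contradicts the choice of order.

Thus Lemma~\ref{lemma:morphism} applies with $\cR''=\cR'$.
\end{proof}

\noindent{\em Proof of Theorem~\ref{thm:main}:} Suppose (ii) holds. After base
change, let $\cR\to\cX$ be a simultaneous resolution with minimal fibres. It
is an isomorphism over $\Delta^*$ and near the boundaries of the fibres. Hence
$\cX|_{\partial\Delta}$ extends to a smooth bundle over $\Delta$, and a power
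of $\psi$ is trivial.

Conversely, if (i) holds then $\cX$ is a fillable generic resolution of
itself. Statement (ii) follows from Proposition~\ref{prop:quotient} or
Proposition~\ref{prop:reduced}.\qed

\end{document}
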